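# Every quantum nilpotent algebra is a quantum cluster algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goodearl and Yakimov proved that a *symmetric* CGL extension satisfying two conditions on its scalars is a quantum cluster algebra, equal to its upper quantum cluster algebra. We prove this for every CGL extension, and show that the local nilpotence axiom can also be dropped. We prove a converse as well: CGL extensions are exactly the quantum cluster algebras attached to an explicit class of exchange matrices. The Poisson analogue of the first result also holds.

## 1. Introduction

Let $K$ be a field and let
$$R=K[x_1][x_2;\sigma_2,\delta_2]\cdots[x_N;\sigma_N,\delta_N]$$
be an iterated Ore extension, with intermediate algebras $R_k$. It is a *CGL extension*, or *quantum nilpotent algebra*, if a torus $H$ acts rationally by automorphisms so that:

- (i) each $x_k$ is an $H$-eigenvector;
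- (ii) each $\delta_k$ is locally nilpotent;
- (iii) $\sigma_k=h_k|_{R_{k-1}}$ for some $h_k\in H$ with $h_kx_k=\lambda_kx_k$, where $\lambda_k$ is not a root of unity.

We call $R$ a *weak CGL extension* if (i) and (iii) hold. Write $\sigma_k(x_j)=\lambda_{kj}x_j$ for $j<k$. A CGL extension is *symmetric* if $\delta_k(x_j)$ always lies in the subalgebra generated by $x_{j+1},\dots,x_{k-1}$, and the reversed order of generators also satisfies (iii).

A *prime element* is a nonzero normal element with a domain as quotient. In a CGL extension, $R_k$ has a unique homogeneous prime element $y_k\notin R_{k-1}$ up to scalars [GY, Theorem 3.6]. Either $y_k=x_k$, or $y_k\in y_jx_k+R_{k-1}$ for some $j<k$. In the second case we write $k=j^+$. The homogeneous primes of $R$ are the $y_j$ for which $j^+$ is undefined.

### Previous results

The main theorem of Goodearl and Yakimov [GY, Theorem 8.2] says that $R$ equals a quantum cluster algebra and its upper quantum cluster algebra, provided $R$ is a **symmetric** CGL extension and:

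- **(A)** the $\lambda_{kj}$ have square roots in $K$ that generate a group with no element of order 2;
- **(B)** there are positive integers $d_j$ with $\lambda_{j^+}^{d_k}=\lambda_{k^+}^{d_j}$ whenever $j^+,k^+$ are defined.

The integral version [GY2], the Poisson version [GY3] and Yakimov's maximal green sequences [Y] also assume symmetry. Lu and Matviichuk [LM] classified symmetric Poisson CGL extensions.

The strongest result I know without symmetry is due to Liu, Lu and Mi [LLM, Theorem A]. They show that a normalized Poisson CGL extension whose ratios $\lambda_{j^+}/\lambda_{k^+}$ are rational is an *upper* cluster algebra. Their theorem does not assert generation by cluster variables and does not cover the quantum case.

### New results

An *exchange matrix* is an integer matrix $\widetilde B=(b_{ik})_{i\in I,k\in J}$, with $J\subseteq I$, whose $J\times J$ part is skew-symmetrizable. Its columns are denoted $b^k$. Indices in $J$ are *mutable* and the others are *frozen*.

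Call $\widetilde B$ **constructible** if it is obtained from the empty matrix by mutations and the following operations.

- **(E1)** Add a new frozen index $*$ with zero row.
- **(E2)** Do (E1), and then make a frozen index $p\ne *$ mutable, with column
$$b^p=\epsilon(g-e_*),\qquad \epsilon=\pm1,\quad g\in\mathbb Z_{\ge0}^I .$$
This is allowed whenever the result is an exchange matrix. That requirement forces $g_p=0$ and $\epsilon b_{pk}\le0$ for $k\in J$.

The quantum seeds of [GY] involve square roots. Section 2 defines seeds without square roots, and shows that they give the seeds of [GY] under (A). Frozen variables count as cluster variables and are not inverted.

Fix a homomorphism $\ell:K^*\to\mathbb Q$ with $\ell(\lambda_k)\neq0$ for all $k$. One exists because the $\lambda_k$ are nonzero vectors of $K^*\otimes\mathbb Q$. It serves only to choose signs.

**Theorem A.** *Let $R$ be a weak CGL extension over any field. There is a quantum seed $\Sigma$ of $\operatorname{Fract}R$, with constructible exchange matrix, such that:*

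1. *$R=\mathcal A(\Sigma)=\mathcal U(\Sigma)$. The same holds after inverting any set of frozen variables.*
2. *There are $a_k\in R_{k-1}$, zero or of the same weight as $x_k$, such that each $x_k-a_k$ is a cluster variable. In these generators $R$ is a CGL extension.*
3. *If (A) holds, then $\Sigma$ is, after rescaling, a quantum seed in the sense of [GY], with the same mutations.*
4. *If $R$ is a CGL extension, the cluster of $\Sigma$ is $(y_1,\dots,y_N)$, and $k$ is mutable exactly when $k^+$ is defined.*
5. *If two CGL presentations differ by interchanging adjacent generators, their seeds (for a common $\ell$) agree up to relabelling or differ by one mutation.*

*Under the hypotheses of [GY, Theorem 8.2], and for suitable $\ell$, the seed $\Sigma$ is the one constructed there.*

Thus symmetry, (B) and local nilpotence are unnecessary even with the original definition of a quantum cluster algebra. Condition (A) only serves to normalize the variables.

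**Theorem B.** *Suppose $K^*$ contains an element of infinite order. The following are equivalent for a $K$-algebra $R$:*

- *(a) $R$ has a CGL presentation;*
- *(b) $R$ has a weak CGL presentation;*
- *(c) $R\cong\mathcal A(\Sigma)$ for a quantum seed $\Sigma$ with constructible exchange matrix.*

*The algebra in (c) depends only on the exchange matrix and the commutation scalars of the cluster. Every constructible matrix occurs.*

Section 7 gives a CGL extension that is not isomorphic to any symmetric one. Section 8 proves the Poisson version, Theorem C.

**Method.** The proof in [GY] produces mutations by reordering the generators, which requires symmetry. We adjoin one generator at a time. The new skew derivation is inner over the fraction field, given by an element with at most one Laurent monomial having a pole along a frozen variable. In a seed where that frozen row has the right sign, the numerator of this monomial is a cluster monomial. This yields the new exchange relation. A combinatorial induction shows that such a seed always exists.

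## 2. Quantum seeds without square roots

A *cluster* in a division $K$-algebra $F$ is a finite family $\mathbf X=(X_i)_{i\in I}$ of nonzero elements that commute up to scalars, whose ordered Laurent monomials $X^f$ ($f\in\mathbb Z^I$) form a basis of an algebra $T$ with $\operatorname{Fract}T=F$. We regard each $X_i$ up to a nonzero scalar. Write
$$X^fX^{f'}=\Omega(f,f')X^{f'}X^f.$$
A *monomial of exponent $f$* is an element of $K^*X^f$. The monomials are the units of $T$. Let $T^{(j)}$ be the subalgebra generated by the $X_i^{\pm1}$ with $i\ne j$.

The least exponent of $X_j$ defines a valuation $v_j$ on $T$, and hence on $F$. Write $u\sim_j u'$ if $v_j(u-u')>v_j(u)$. This equivalence relation on $F^*$ respects products and inverses. Equivalent monomials of one cluster are equal.

A *quantum seed* $\Sigma$ consists of a cluster, an exchange matrix $\widetilde B$, and monomials $Y_k$ of exponent $b^k$ ($k\in J$) such that
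$$Y_kX_i=q_k^{\delta_{ki}}X_iY_k,\qquad q_k\text{ not a root of unity}.\tag{1}$$
It follows that the $b^k$ are linearly independent and that
$$q_k^{b_{kj}}=\Omega(b^k,b^j)=q_j^{-b_{jk}}.\tag{2}$$

Let $[f]_+$ denote the coordinatewise positive part. For $k\in J$ put $X_i'=X_i$ for $i\ne k$, and
$$X_k'=X^{-e_k+[-b^k]_+}(1+Y_k),\qquad Y_k'=(q_kY_k)^{-1}.$$
Thus $X_k'=m_-+m_+$, with $m_\pm$ a monomial of exponent $-e_k+[\pm b^k]_+$.

**Lemma 2.1.** *The family $\mathbf X'$ is a cluster with the same valuations $v_j$ for $j\neq k$. For each $j\in J\setminus\{k\}$ there is a unique $\mathbf X'$-monomial $Y_j'\sim_jY_j$. These data form a seed $\mu_k\Sigma$ with matrix $\mu_k\widetilde B$ and the same scalars $q_j$. Moreover $\mu_k\mu_k\Sigma=\Sigma$.*

*Proof.* By (1), $X_k'$ commutes up to scalars with the other $X_i$. Also $v_j(X_k')=0$ for $j\ne k$.

Consider $\sum_n X_k'^{\,n}a_n$ with $a_n\in T^{(k)}$. After left multiplication by a power of $X_k'$, its summands lie in $T$ and have distinct $X_k$-degrees. So the sum vanishes only if all $a_n$ do, and its $v_j$-value is $\min v_j(a_n)$. Furthermore
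$$X_k'X_k=q_k\,m_-X_kY_k\,(1+Y_k'),\tag{3}$$
so $\mathbf X'$ generates $F$. This proves the first assertion.

If $b_{kj}=0$, take $Y_j'=Y_j$. It satisfies (1) because $b_{jk}=0$.

Otherwise let $s$ be the sign of $b_{kj}$. Then $b_{jk}$ has sign $-s$, so $X_k'\sim_jm_s$. Define an involution $E$ of $\mathbb Z^I$ by
$$Ee_k=-e_k+[sb^k]_+,\qquad Ee_i=e_i\quad(i\ne k).$$
An $\mathbf X'$-monomial of exponent $f$ is $\sim_j$-equivalent to an $\mathbf X$-monomial of exponent $Ef$. Hence $Y_j'$ exists and has exponent $Eb^j$, which is column $j$ of $\mu_k\widetilde B$. Since $E$ preserves the $j$-th coordinate, $Y_j'X_i'\sim_jq_j^{\delta_{ji}}X_i'Y_j'$. Both sides are monomials, so they are equal.

Relation (1) for $Y_k'$ is immediate. Involutivity follows from (3) and the uniqueness of $Y_j'$. ∎

Let $T^+(\Sigma)\subseteq T(\Sigma)$ be the span of the monomials with nonnegative frozen exponents. Let $\mathcal A(\Sigma)$ be the algebra generated by the clusters of all seeds $\Sigma'$ mutation-equivalent to $\Sigma$. Put
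$$\mathcal U^\circ(\Sigma)=\bigcap_{\Sigma'}T(\Sigma'),\qquad \mathcal U(\Sigma)=\bigcap_{\Sigma'}T^+(\Sigma').$$
The next lemma extends the quantum Laurent phenomenon of [BZ, GY] to these seeds.

**Lemma 2.2.** $\mathcal A(\Sigma)\subseteq\mathcal U(\Sigma)=\mathcal U^\circ(\Sigma)\cap T^+(\Sigma)$.

*Proof.* Write $T_k=T(\mu_k\Sigma)$. Comparing $X_k$-degrees gives
$$T\cap T_k=\bigoplus_{n\ge0}X_k^nT^{(k)}\oplus\bigoplus_{n>0}X_k'^{\,n}T^{(k)},\qquad
X_k'^{\,n}T^{(k)}=X_k^{-n}T^{(k)}\prod_{r=0}^{n-1}(1+q_k^{-r}Y_k).\tag{4}$$
For distinct $j,k\in J$ we claim that
$$T\cap T_j\cap T_k\subseteq S:=T_k\cap T(\mu_j\mu_k\Sigma).$$
Grade $T_k$ by the exponent of $X_j$. By (4) for $\mu_k\Sigma$, the subring $S$ is graded and contains every component of nonnegative degree. In particular $X_k\in S$.

The new variable $X_j^\dagger=n_-(1+Y_j)$ of $\mu_j\Sigma$ also lies in $S$. If $b_{kj}=0$, it is the new variable of $\mu_j\mu_k\Sigma$. Otherwise choose an $\mathbf X'$-monomial $n_-'\sim_jn_-$. We have $X_j^\dagger\in T_k$, since it involves no negative power of $X_k$. The difference $X_j^\dagger-n_-'(1+Y_j')$ has $v_j\ge0$, so it lies in $S$. So does $n_-'(1+Y_j')$.

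Let $u\in T\cap T_j\cap T_k$. By (4) for $T\cap T_j$, we now have $uX_k^r\in S$ for large $r$. It remains to show that $u\in T_k$ and $uX_k\in S$ imply $u\in S$.

If $b_{jk}\ne0$, then by (3) $X_k$ is a degree-zero unit of $S$ plus a term of positive degree. So the lowest component of $u$ lies in $S$. Subtract it and repeat.

If $b_{jk}=0$, then $X_k=m(1+Y_k')$ has degree zero, with $m$ a unit of $S$. The algebra $T_k^{(j)}$ is a free right module over the commutative Laurent polynomial ring $K[Y_j'^{\pm1},Y_k'^{\pm1}]$. In that ring, $1+Y_k'$ is coprime to every nonzero polynomial in $Y_j'$. Applying (4) degree by degree gives $um\in S$. This proves the claim.

By the claim and involutivity, $T\cap\bigcap_kT_k$ is invariant under mutation. It contains $\mathbf X$, so $\mathcal A\subseteq\mathcal U^\circ$. Finally, the frozen valuations are common to all seeds and are nonnegative on all cluster variables. ∎

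Let $H(\Sigma)\cong\operatorname{Hom}(\operatorname{coker}\widetilde B,K^*)$ be the group of automorphisms of $F$ that rescale each $X_i$ and fix each $Y_k$. It preserves the $v_j$, so it is unchanged by mutation. Hence it rescales every cluster variable.

**Lemma 2.3.** *Suppose $R=\mathcal A(\Sigma)=\mathcal U(\Sigma)$. Then every frozen variable is a prime element of $R$. Moreover, $R$ and the cluster determine $J$, and determine each $Y_k$ up to inversion.*

*Proof.* Conjugation by a frozen $X_i$ lies in $H(\Sigma)$, so $X_i$ is normal. By Lemma 2.2, $X_iR=\{u\in R:v_i(u)>0\}$, which is completely prime.

Consider the right $T^{(k)}$-module generated by $R\cap X_k^{-1}T^{(k)}$. It is zero for frozen $k$. For mutable $k$ it equals $X_k^{-1}(1+Y_k)T^{(k)}$, by (4). This determines $1+Y_k$ up to a monomial factor, and hence $Y_k$ up to inversion. ∎

**Lemma 2.4.** *Suppose $\operatorname{coker}\widetilde B$ is torsion-free, and all values of $\Omega$ are squares in a subgroup $G\subseteq K^*$ with no element of order 2. Then $\Sigma$ comes from a seed in the sense of [GY], compatibly with all mutations.*

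*Proof.* Squaring is injective on $G$, so $\omega=\sqrt\Omega$ is an alternating bicharacter. It satisfies $\omega(b^k,e_i)=t_k^{\delta_{ki}}$, where $t_k^2=q_k$.

Choose monomials $M(f)$ of exponent $f$ with $M(f)M(f')=\omega(f,f')M(f+f')$. The $b^k$ are part of a basis of $\mathbb Z^I$. After multiplying $M$ by a character, we may therefore assume
$$Y_j=t_j^{-1}M(b^j)\qquad(j\in J).\tag{5}$$
Now $(M,\widetilde B)$ is a seed of [GY]. By [GY, Proposition 2.6 and Corollary 2.11], its mutation $M'$ at $k$ has bicharacter $\omega(E\cdot,E\cdot)$ for either sign $s$, has the same $t_j$, and satisfies
$$M'(e_k)=M(-e_k+[-b^k]_+)+M(-e_k+[b^k]_+)=M(-e_k+[-b^k]_+)(1+Y_k).$$
We have $M'(f)=M(f)$ when $f_k=0$. When $b_{kj}\ne0$ we have $M'(f)\sim_jM(Ef)$, since this holds for basis vectors. Hence (5) persists under mutation. ∎

## 3. Frozen rows of constructible matrices

Mutation multiplies $\widetilde B$ on both sides by unimodular matrices. Operation (E1) adds a summand $\mathbb Z$ to the cokernel, and (E2) leaves the cokernel unchanged. So constructible matrices have torsion-free cokernel.

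A seed in which a frozen row has constant sign is *optimized* in the terminology of [GHKK]. The following lemma is a sign-persistence statement of the kind studied in [CL].

**Lemma 3.1.** *Let an exchange matrix have mutable set $J\sqcup\{p\}$ and a frozen index $z$. Suppose $b_{ip}\ge0$ for all $i\in J\cup\{z\}$. Then $b'_{zp}\ge0$ after any sequence of mutations in $J$.*

*Proof.* Delete the other frozen rows and take an ordinary commutative seed $\mathbf t$ with this matrix. Put $\hat y_j=t^{b^j}$.

Mutation at $k\in J$ multiplies $\hat y_p$ by $(1+\hat y_k^{-s})^{-b_{kp}}$, where $s$ is the sign of $b_{kp}$. If $b_{kp}\ne0$, then $\hat y_k^{-s}$ has positive $t_p$-exponent. The valuation $v_p$ is unchanged, as in Lemma 2.1. So in the final seed $\mathbf t'$ we have
$$t'^{\,b'^p}\sim_p t^{b^p}.$$
By hypothesis, $t^{b^p}$ is a product of nonnegative powers of cluster variables. Regard $p$ and $z$ as frozen. Laurent expansions of cluster variables are polynomial in the frozen variables [FZ, Proposition 11.2]. So every term in the $\mathbf t'$-expansion of $t^{b^p}$ has nonnegative $t_z$-exponent. The monomial $t'^{\,b'^p}$ is one of these terms. ∎

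**Proposition 3.2.** *Any given frozen row of a constructible matrix can be made nonnegative by mutations. It can also be made nonpositive by mutations.*

*Proof.* The property is preserved by mutation and by (E1). Suppose it holds for an $I\times J$ matrix, and apply (E2). Mutation commutes with negation, so assume $\epsilon=1$. Then
$$b_{ip}\ge0\ \ (i\in I),\qquad b_{pk}\le0,\ \ b_{*k}=0\ \ (k\in J),\qquad b_{*p}=-1.$$
Mutations in $J$ act on the old submatrix as before.

*The row $*$.* It is already nonpositive. To make it nonnegative, first mutate in $J$ until $b_{pk}\ge0$ for all $k\in J$. This is possible because $p$ was frozen in the old matrix, and it leaves row $*$ unchanged. Then mutate at $p$. Since $b_{*p}b_{pk}\le0$, row $*$ becomes $e_p$.

*An old frozen row $z\neq p$.* Mutate in $J$ until $b_{zk}\ge0$ for all $k\in J$. By Lemma 3.1, $b_{zp}\ge0$ as well.

For the opposite sign, start instead by mutating at $p$. This negates column $p$. It does not change $b_{ik}$ for $i\in J\cup\{z\}$ and $k\in J$, because $b_{ip}b_{pk}\le0$. Now mutate in $J$ until $b_{zk}\le0$ for all $k\in J$. Lemma 3.1, applied to the negated matrix, gives $b_{zp}\le0$. ∎

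## 4. From seeds to Ore extensions

Call a seed $\widehat\Sigma$ an *elementary extension* of $\Sigma$ if its cluster is $\mathbf X\cup\{X_*\}$, it has the same $Y_k$ for $k\in J$, and its matrix arises by (E1) or (E2). Define $x=w+d$ as follows.

- In case (E1), $x=w=X_*$ and $d=0$.
- In case (E2), $x$ is the new variable of $\mu_p\widehat\Sigma$, scaled so that $w=X_p^{-1}X_*$ and $d$ is a monomial of exponent $g-e_p$.

**Proposition 4.1.** *If $A=\mathcal A(\Sigma)=\mathcal U(\Sigma)$, then*
$$\mathcal A(\widehat\Sigma)=\mathcal U(\widehat\Sigma)=A[x;\sigma,\delta],$$
*where $\sigma\in H(\Sigma)$ is conjugation by $w$ and $\delta$ is locally nilpotent.*

*Proof.* The monomial $w$ commutes with $Y_k$ for $k\in J$, so $\sigma\in H(\Sigma)$. For $u\in F=\operatorname{Fract}A$ we have
$$xu=\sigma(u)x+\delta(u),\qquad \delta(u)=du-\sigma(u)d.$$
In case (E1), $\delta=0$. In case (E2), $w^{-1}d\in K^*Y_p^{\epsilon}$ commutes with $X_i$ for $i\ne p$. So $\delta(X_i)=0$ for $i\ne p$, and $\delta(X_p)\in KX^g$. Thus $\delta$ preserves $T^+(\Sigma)$, and is locally nilpotent there because it lowers the $X_p$-degree. It also preserves $\mathcal U^\circ(\Sigma)$, which contains $d$. By Lemma 2.2 it preserves $A$.

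The powers of $x$ are left linearly independent over $F$. So $R=\bigoplus_{n\ge0} Ax^n$ is the stated Ore extension.

Mutations in $J$ give the clusters of $\Sigma$ with $X_*$ appended, and $x$ is a cluster variable. Hence $R\subseteq\mathcal A(\widehat\Sigma)\subseteq\mathcal U(\widehat\Sigma)$.

Conversely, let $u\in\mathcal U(\widehat\Sigma)$. For every $\Sigma'$ mutation-equivalent to $\Sigma$,
$$u\in\bigoplus_{n\ge0}T(\Sigma')X_*^n=\bigoplus_{n\ge0}T(\Sigma')w^n=\bigoplus_{n\ge0}T(\Sigma')x^n.$$
Therefore $u=\sum u_nx^n$ with $u_n\in\mathcal U^\circ(\Sigma)$. By Lemma 2.2, it suffices to show $u_n\in T^+(\Sigma)$.

In case (E1) this follows from $u\in T^+(\widehat\Sigma)$. In case (E2), use $u\in T^+(\mu_p\widehat\Sigma)$. For large $r$, the element $ux^r$ lies in the algebra generated by $T^+(\Sigma)$, $x$ and $X_*=X_px-X_pd$. Since $X_pd\in T^+(\Sigma)$, that algebra is $\bigoplus_{n\ge0} T^+(\Sigma)x^n$. Comparing coefficients finishes the proof. ∎

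## 5. From Ore extensions to seeds

We prove by induction on $N$ that a weak CGL extension $R$ has a seed $\Sigma$ with the following properties.

- (P1) The matrix is constructible and $R=\mathcal A(\Sigma)=\mathcal U(\Sigma)$.
- (P2) $H$ acts through $H(\Sigma)$, and $\ell(q_k)>0$ for all mutable $k$.
- (P3) Every $H$-fixed central element of $\operatorname{Fract}R$ is a scalar.

These properties are invariant under mutation. For $N=0$ take the empty seed.

For the induction step write $R=A[x;\sigma,\delta]$, $h=h_N$, $\lambda=\lambda_N$ and $F=\operatorname{Fract}A$. Let $\Sigma$ be such a seed for $A$. Extend $\sigma$ and $\delta$ to $F$. Applying $h$ to $xu=\sigma(u)x+\delta(u)$ gives $\sigma\delta=\lambda\delta\sigma$. In a given cluster, write $\sigma(X^f)=\chi(f)X^f$.

### Step 1. The derivation is inner

This is a form of derivation deletion; compare [Ca, GL, J]. We claim that there is a unique $d\in F$ with
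$$\delta(u)=du-\sigma(u)d\quad(u\in F),\qquad \sigma(d)=\lambda d,\tag{6}$$
and that $d\in\mathcal U^\circ(\Sigma)$.

The difference $e$ of two solutions satisfies $eu=\sigma(u)e$. Taking $u=e$ gives $e^2=\lambda e^2$, so $e=0$.

For existence, take any cluster of the mutation class, with torus $T$. Since $\delta(X_i)\in A\subseteq T$, the map $\delta$ preserves $T$. It is a finite sum of nonzero $\sigma$-derivations $\delta_m$ of degrees $m\in\mathbb Z^I$. The relation $\sigma\delta=\lambda\delta\sigma$ gives $\chi(m)=\lambda$ for each of them.

Write $\delta_m(X^f)=c(f)X^fX^m$. The Leibniz rule reads
$$c(f+f')=\chi(f)c(f')+c(f)\Omega(m,f').$$
Comparing $c(f+m)$ with $c(m+f)$ gives
$$(1-\lambda)c(f)=c(m)\bigl(\Omega(m,f)-\chi(f)\bigr).$$
So $d_m=c(m)(1-\lambda)^{-1}X^m$ satisfies
$$\delta_m(X^f)=d_mX^f-\sigma(X^f)d_m=\bigl(\Omega(m,f)-\chi(f)\bigr)X^fd_m.\tag{7}$$
Then $d=\sum d_m\in T$ solves (6). By uniqueness $d$ is independent of the cluster, so $d\in\mathcal U^\circ(\Sigma)$. Uniqueness also shows that $d$, and hence each $d_m$, has the $H$-weight of $x$.

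Put $w=x-d$. Then $wu=\sigma(u)w$ for $u\in F$, and $\operatorname{Fract}R=\operatorname{Fract}F[w;\sigma]$.

This gives (P3) for $R$, a rationality statement that goes back to [GL]. Expand an $H$-fixed central element as a Laurent series $\sum u_iw^i$ over $F$. Commutation with $w$ gives $\sigma(u_i)=u_i$, and $h$-invariance gives $\lambda^i\sigma(u_i)=u_i$. So the element lies in $F$, and it is a scalar by induction.

### Step 2. There is at most one polar term

Fix a cluster. Call an exponent $m$ of $d$ *polar at $r$* if $r$ is frozen and $m_r<0$. For such an $m$, put $\phi=\Omega(m,\cdot)/\chi$.

For $i\ne r$, the exponent $m+e_i$ cannot occur in $\delta(X_i)\in T^+$. By (7), $\phi(e_i)=1$. Hence
$$\phi(e_r)^{m_r}=\phi(m)=\lambda^{-1}.$$
In particular $\phi(e_r)\ne1$, so $m+e_r$ does occur in $\delta(X_r)\in T^+$. It follows that
$$m_r=-1,\qquad m_i\ge0\ \text{ for frozen }i\ne r,\qquad \Omega(m,f)=\chi(f)\lambda^{f_r}.\tag{8}$$

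Suppose also that $m'$ is polar at $r'$. Then
$$1=\Omega(m,m')\,\Omega(m',m)=\lambda^{2+m'_r+m_{r'}}.$$
If $r\ne r'$, the exponent is at least 2, which is impossible. So $r=r'$. By (8), $d_md_{m'}^{-1}$ is then central in $F$. It is also $H$-fixed, so (P3) gives $m=m'$.

### Step 3. Extending the seed

**Case $d\in A$.** Put $a=d$ and $X_*=w=x-a$. This element commutes with each $Y_k$, because $\sigma(Y_k)=Y_k$. We obtain an elementary extension of type (E1).

**Case $d\notin A$.** By Lemma 2.2, $v_p(d)<0$ for some frozen $p$. Let $\epsilon$ be the sign of $\ell(\lambda)$. By Proposition 3.2 we may mutate $\Sigma$ so that
$$\epsilon b_{pk}\le0\qquad(k\in J).$$
Let $m$ be the unique polar exponent of $d$ in this cluster. It is polar at $p$. Since $\chi(b^k)=1$, equations (1) and (8) give
$$q_k^{m_k}=\Omega(b^k,m)=\lambda^{-b_{pk}}.$$
Applying $\ell$ shows that $m_k\ge0$ for every $k\in J$. Thus $g=m+e_p$ is nonnegative and $g_p=0$.

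Consequently $d_m\in K^*X_p^{-1}X^g\subseteq\mathcal U^\circ(\Sigma)$. As $d_m$ is the only polar term,
$$a:=d-d_m\in\mathcal U^\circ(\Sigma)\cap T^+(\Sigma)=A.$$

Append $X_*=X_pw$ to the cluster, and put
$$Z=w^{-1}d_m,\qquad Y_p=Z^\epsilon,\qquad q_p=\lambda^\epsilon.$$
Then $Y_p$ has exponent $\epsilon(g-e_*)$. We check (1).

- By (8), $ZX_i=\lambda^{\delta_{pi}}X_iZ$ for $i\in I$.
- $Z$ commutes with $X_*\in K^*X^gZ^{-1}$, since $g_p=0$.
- Each old $Y_k$ commutes with $X_p$ and $w$, and hence with $X_*$.

So (1) holds, and therefore so does (2). Applying $\ell$ to (2) shows that the positive rationals $\ell(q_k)$ skew-symmetrize the new principal part. We obtain an elementary extension of type (E2), whose mutation at $p$ produces the variable
$$w+d_m=x-a.$$

In both cases Proposition 4.1 gives $\mathcal A(\widehat\Sigma)=\mathcal U(\widehat\Sigma)=R$, because $A$ and $x-a$ generate $R$. This is (P1). Property (P2) holds because $w$ and $d_m$ have the weight of $x$. The induction is complete. ∎

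## 6. Proofs of Theorems A and B

**Proof of Theorem A.** At each stage of Section 5, undo the auxiliary mutations in $J$ after extending the seed. The resulting cluster of $R_k$ is that of $R_{k-1}$ with $X_*$ appended. Let $\Sigma$ be the final seed.

(1) The first assertion is (P1). Inverting a set of frozen variables in the definition of $\mathcal U$ removes the corresponding conditions $v_i\ge0$. By Lemma 2.2 this gives exactly the localization of $R$ at those variables, which is also the localized cluster algebra.

(2) Take the elements $a$ of Step 3. Local nilpotence follows from Proposition 4.1.

(3) The values of $\Omega$ lie in the group generated by the $\lambda_{kj}$. Indeed, mutation does not change the group generated by these values, and the commutation scalars of $w$ with the old variables are eigenvalues of $\sigma_k$ on $R_{k-1}$. Apply Lemma 2.4.

(4) By Lemma 2.3, the variable $X_*$ added at stage $k$ is a homogeneous prime of $R_k$ outside $R_{k-1}$. So it is a scalar multiple of $y_k$. Its leading coefficient in $x_k$ is $1$ in case (E1) and $X_p$ in case (E2). So (E2) occurs exactly when $k=p^+$.

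(5) Use [GY, Theorems 4.2 and 4.3], which do not assume symmetry. Up to scalars, either the two clusters agree after relabelling, or they differ only by
$$y_k'=y_k^{-1}(M_1+M_2).$$
Here $M_1,M_2$ are monomials with nonnegative exponents and disjoint supports that avoid $k$.

In the second case $k$ is mutable, and (4) gives $y_k'\in X_k'T^{(k)}$. Also $X_k'\in R$ is a Laurent polynomial in the second cluster, so $X_k'\in y_k'T^{(k)}$. The two elements thus differ by a monomial factor. Both have $v_j=0$ for all $j\ne k$, so the factor is a scalar. In either case, Lemma 2.3 and the condition $\ell(q_j)>0$ identify the seeds.

Finally, assume the hypotheses of [GY, Theorem 8.2]. By (B) we may choose $\ell$ negative on all $\lambda_{k^+}$. Then $q_k=\lambda_{k^+}^{-1}$, as in [GY], and Lemma 2.3 identifies the two seeds. ∎

**Proof of Theorem B.** Clearly (a) implies (b), and Theorem A shows that (b) implies (c).

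For (c)⇒(a), we show by induction on $|I|$ that $\mathcal A=\mathcal U$, and that this algebra is a CGL extension for the group of the seed. That group is a torus because the cokernel is torsion-free.

After mutation, the given seed is an elementary extension $\widehat\Sigma$ of a seed $\Sigma$ with constructible matrix. Proposition 4.1 gives the last Ore extension. The restriction $H(\widehat\Sigma)\to H(\Sigma)$ is onto, so the earlier $h_k$ lift. It remains to lift $\sigma$ suitably.

In case (E1), lift $\sigma$ with any eigenvalue of infinite order on $x$. In case (E2), the lift fixes $w^{-1}d$, and (1) gives $\sigma(d)=q_p^\epsilon d$. So it multiplies $x=w+d$ by $q_p^\epsilon$, which is not a root of unity.

The columns $b^k$ are part of a basis of $\mathbb Z^I$. Hence rescaling the cluster removes the scalars in the $Y_k$, and the algebra depends only on $(\widetilde B,\Omega)$. For the same reason, any non-roots of unity with $q_k^{b_{kj}}=q_j^{-b_{jk}}$ arise from some $\Omega$ satisfying (1). One may take $q_k=q^{d_k}$, where $q$ has infinite order and $(d_k)$ is a skew-symmetrizer. ∎

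## 7. An algebra with no symmetric presentation

Let $q\in K^*$ have infinite order. Take a cluster $(a,c,y,z)$ with
$$ac=ca,\quad cy=yc,\quad ay=qya,\quad az=qza,\quad zc=qcz,\quad zy=qyz.$$
Let $a,c$ be mutable, with $Y_a=y^{-1}c$ and $Y_c=(ay)^{-1}z$. This is a seed. Its matrix is obtained by two operations (E1) followed by two operations (E2).

Put $b=a^{-1}(y+c)$ and $e=c^{-1}(z+ay)$. By Proposition 4.1 and the proof of Theorem B, the cluster algebra $D$ is a CGL extension in the generators $c,a,b,e$. With $y=ab-c$, its relations are
$$ac=ca,\qquad bc=cb,\qquad ba=q^{-1}ab+(1-q^{-1})c,$$
$$ea=q^{-1}ae,\qquad eb=q^2be+q(1-q)y,\qquad ec=qce+(1-q)ay.$$

**Proposition 7.1.** *The algebra $D$ is not isomorphic to any symmetric CGL extension.*

*Proof.* The matrix of $q$-exponents has Pfaffian 1, so the quantum tori of all seeds are simple. They are noetherian Ore localizations of $D$. Hence a nonzero normal element of $D$ is a unit, and so a monomial, in each of them. It therefore lies in some $K^*y^iz^j$.

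So $y$ and $z$ are the only prime elements up to scalars. No automorphism interchanges $Ky$ and $Kz$, since $zy=qyz$ and $q^2\ne1$. Thus $y,z$ are the homogeneous primes of every CGL presentation.

Grade $D$ by
$$\deg a=\deg e=(1,0),\qquad \deg b=(0,1),\qquad\deg c=(1,1).$$
In degree $(i,j)$, conjugation by $y$ is multiplication by $q^{j-i}$, and conjugation by $z$ is multiplication by $q^{2j-i}$. These two scalars determine $(i,j)$.

Suppose $x_1,\dots,x_M$ give a symmetric presentation. They commute up to scalars with the homogeneous primes [GY, §3.4], so they are homogeneous for this grading. Enlarge the torus to include the grading action. Comparing Hilbert series shows that $M=4$ and that the generators have the four degrees listed above.

There are two homogeneous primes, so $k^+$ is defined for exactly two indices. For each such $k$, [GY, Corollary 5.11] gives a nonzero element of degree $\deg x_k+\deg x_{k^+}$ in the subalgebra generated by $x_{k+1},\dots,x_{k^+-1}$. So $k^+\ge k+2$, which forces $1^+=3$ and $2^+=4$.

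The degrees of the two primes are then multiples of $\deg x_2$ and $\deg x_3$. But $\deg z=(2,1)$ is not a multiple of the degree of any generator. ∎

## 8. The Poisson case

**Theorem C.** *Let $\operatorname{char}K=0$. Let $R=K[x_1,\dots,x_N]$ be a Poisson algebra with a rational Poisson action of a torus $H$ for which the $x_k$ are eigenvectors. Suppose there are $h_k\in\operatorname{Lie}H$ with $h_kx_k=\lambda_kx_k$, $\lambda_k\ne0$, and*
$$\{x_k,u\}-(h_ku)\,x_k\in R_{k-1}\qquad(u\in R_{k-1}).$$
*Then $R=\mathcal A(\Sigma)=\mathcal U(\Sigma)$ for an ordinary seed $\Sigma$ with constructible matrix. All its clusters are log-canonical and consist of $H$-eigenvectors.*

This covers every Poisson CGL extension. It removes the rationality hypothesis of [LLM] and adds generation by cluster variables. The unique polar monomial below was found in the initial cluster in [LLM, Theorem A(1)].

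*Proof.* We repeat the induction of Section 5 with ordinary seeds, $Y_k=X^{b^k}$, and a $\mathbb Q$-linear map $\ell:K\to\mathbb Q$ that is nonzero on all $\lambda_k$. Replace (1) by
$$\{X^f,X^{f'}\}=\Omega(f,f')X^{f+f'},\qquad \Omega(b^k,e_i)=q_k\delta_{ki}.$$
This compatibility is preserved by mutation, with the same $q_k$ [GSV]. In (P3), read "Poisson central". Lemma 2.2 becomes the ordinary Laurent phenomenon.

*Step 1.* Let $\sigma$ be the derivation given by $h=h_N$, and write $\sigma(X^f)=\chi(f)X^f$. The derivation $\delta(u)=\{x,u\}-\sigma(u)x$ of $F$ satisfies $[\sigma,\delta]=\lambda\delta$. The Jacobi identity gives
$$\delta\{u,u'\}=\{\delta u,u'\}+\{u,\delta u'\}+\sigma(u)\delta(u')-\delta(u)\sigma(u').$$
For a nonzero component $\delta_m(X^f)=c(f)X^{f+m}$, put $\phi=\Omega(m,\cdot)-\chi$. The two identities say that $\phi(m)=-\lambda$ and $c(f)\phi(f')=c(f')\phi(f)$.

So $d_m=-c(m)\lambda^{-1}X^m$ satisfies $\delta_m(X^f)=\phi(f)X^fd_m$. The sum $d=\sum d_m$ satisfies
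$$\delta(u)=\{d,u\}-\sigma(u)d,\qquad\sigma(d)=\lambda d.$$
The difference $e$ of two solutions has $0=\{e,e\}=\lambda e^2$. Hence $d$ is unique, lies in $\mathcal U^\circ$, and has the weight of $x$.

Put $w=x-d$, so that $\{w,u\}=\sigma(u)w$. An $H$-fixed Poisson central series $\sum u_iw^i$ has $\sigma(u_i)=0$ and $\sigma(u_i)+i\lambda u_i=0$. This gives (P3).

*Step 2.* If $m$ is polar at $r$, then $\phi(e_i)=0$ for $i\ne r$, and $m_r\phi(e_r)=-\lambda$. As before, $m_r=-1$, the other frozen coordinates are nonnegative, and $\phi(f)=\lambda f_r$. Two polar exponents satisfy $\lambda(2+m'_r+m_{r'})=0$. So $r=r'$, and then $m=m'$ by (P3).

*Step 3.* If $d\in A$, adjoin $w$ by (E1). Otherwise choose $p$, $\epsilon$ and the seed as before. The identity $q_km_k=-\lambda b_{pk}$ gives $m_k\ge0$ for $k\in J$, so $a=d-d_m\in A$.

Rescale $x$ so that $d_m=X^m$, and put $X_*=X_pw$ and $g=m+e_p$. Then
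$$X_p\,(x-a)=X_*+X^g.$$
This is the exchange relation for the column $\epsilon(g-e_*)$. That column is compatible, with $q_p=\epsilon\lambda$, and the $\ell(q_k)$ again skew-symmetrize the principal part. The two inclusions in the proof of Proposition 4.1 apply verbatim to the commutative ring $A[x-a]=R$. ∎

## References

- [BZ] A. Berenstein, A. Zelevinsky, *Quantum cluster algebras*, Adv. Math. 195 (2005).
- [Ca] G. Cauchon, *Effacement des dérivations et spectres premiers des algèbres quantiques*, J. Algebra 260 (2003).
- [CL] P. Cao, F. Li, *Uniformly column sign-coherence and the existence of maximal green sequences*, arXiv:1712.00973.
- [FZ] S. Fomin, A. Zelevinsky, *Cluster algebras II: Finite type classification*, Invent. Math. 154 (2003).
- [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).
- [GL] K. R. Goodearl, E. S. Letzter, *The Dixmier–Moeglin equivalence in quantum coordinate rings and quantized Weyl algebras*, Trans. Amer. Math. Soc. 352 (2000).
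- [GSV] M. Gekhtman, M. Shapiro, A. Vainshtein, *Cluster Algebras and Poisson Geometry*, AMS, 2010.
- [GY] K. R. Goodearl, M. T. Yakimov, *Quantum cluster algebra structures on quantum nilpotent algebras*, Mem. Amer. Math. Soc. 247 (2017); arXiv:1309.7869.
- [GY2] K. R. Goodearl, M. T. Yakimov, *Integral quantum cluster structures*, Duke Math. J. 170 (2021).
- [GY3] K. R. Goodearl, M. T. Yakimov, *Cluster algebra structures on Poisson nilpotent algebras*, Mem. Amer. Math. Soc. 290 (2023).
- [J] D. A. Jordan, *Skew derivations of quantum tori and quantum spaces*, arXiv:2405.10848.
- [LLM] Z. Liu, J.-H. Lu, Y. Mi, *Mutation matrices from Poisson CGL extensions*, arXiv:2607.07028.
- [LM] J.-H. Lu, M. Matviichuk, *Deformations of T-log-symplectic log-canonical Poisson structures and symmetric Poisson CGL extensions*, arXiv:2503.05644.
- [Y] M. Yakimov, *Maximal green sequences for quantum and Poisson CGL extensions*, arXiv:2603.14376.
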